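\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[font=small,labelfont=bf]{caption}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oh}{\widehat{O}}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Dynamic Weighted Bipartite Matching:\\ Exact Solutions in Truly Subquadratic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The dynamic assignment problem is to maintain a minimum-cost perfect matching between the rows and columns of a changing $n\times n$ matrix. It is the $(\min,+)$ counterpart of the dynamic determinant problem, and it contains maximum-weight bipartite matching, minimum-weight disjoint paths and shortest paths with negative weights. The Hungarian method handles an update in $O(n^2)$ time. Dynamic matrix inverse is faster when the weights are very small, but for polynomially bounded weights no polynomial improvement was known.

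We give a Monte Carlo algorithm with worst-case update time $O(n^{1.9999}\polylog W)$ for integer weights of absolute value at most $W$. An update may replace a whole row. After each update the algorithm outputs an exactly optimal matching and an optimal dual solution.

The obstacle is that one update can change every edge of the matching. We therefore do not update the matching at all. For each row we maintain a market equilibrium in which this row has unlimited supply and all other rows have a little spare capacity. The equilibrium confines the partner of the row to $n^{1-\Omega(1)}$ columns, and the spare capacity lets us repair it locally. The repairs use the recent data structure of Alman and Vassilevska Williams for thin matrix products.
\end{abstract}

\section{Introduction}

In the \emph{dynamic assignment} problem, an $n\times n$ matrix of integer costs changes over time, and the task is to keep a minimum-cost perfect matching between its rows and columns. An \emph{element update} changes one cost and a \emph{row update} changes all costs in one row. In graph terms, this is exact maximum-weight bipartite matching under edge updates, or under node updates on one side. The optimal cost is the determinant of the matrix over the $(\min,+)$ semiring. We write $W\ge2$ for a bound on the absolute values of the costs.

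The classical solution performs one step of the Hungarian method \cite{Kuh55} per update and takes $O(n^2)$ time (see \cite{MSD07}). Today $n^{2+o(1)}$ time is enough to solve the problem from scratch when $W=\poly(n)$ \cite{BCK23}. The known faster dynamic algorithms come from dynamic matrix inverse. Sankowski \cite{San04,San07} used it to maintain the size of a maximum matching in subquadratic time. Van den Brand, Nanongkai and Saranurak \cite{BNS19} improved this to $O(n^{1.407})$ per edge update, and obtained $O(n^{1.529})$ per node update on one side of a bipartite graph. Weights cost these methods a factor polynomial in $W$, and the output is a number and not a matching. Both limitations appear among the open problems of \cite{BNS19}, where the first is posed for distances.

\emph{Can an exact weighted matching be updated polynomially faster than it can be recomputed?} For a long time the expected answer was no. Abboud and Vassilevska Williams \cite{AW14}, extending \cite{RZ04}, showed that such an algorithm with truly subcubic pre-processing would solve all-pairs shortest paths (APSP) in truly subcubic time. Alman and Vassilevska Williams \cite{AV26} have now found a truly subcubic algorithm for APSP. This removes the evidence of hardness, but it gives no dynamic algorithm, because the reduction goes in the other direction. Even a fast dynamic shortest path algorithm would not obviously help. It could find the augmenting path, but augmenting may reverse $\Theta(n)$ arcs of the graph that it has to maintain.

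In this paper we answer the question positively.

\subsection{Our Results (Details in Sections \ref{sec:main} and \ref{sec:oracle})}

For a cost matrix $a$, a \emph{dual solution} is a vector $p$ of row prices such that an optimal matching matches each column $j$ to a row $i$ minimizing $a(i,j)+p(i)$.

\begin{theorem}\label{thm:main}
There is a Monte Carlo algorithm that maintains an $n\times n$ matrix with integer entries in $[-W,W]$ under row updates, with pre-processing time $O(n^{2.9992}\polylog W)$ and worst-case update time
\[
O(n^{1.9999}\polylog W).
\]
After each update it outputs a minimum-cost perfect matching, its cost, and a dual solution. On any fixed sequence of polynomially many updates, all outputs are correct with high probability. This remains true if the updates are chosen adaptively from the earlier optimal costs and dual solutions.
\end{theorem}

To our knowledge, no $O(n^{2-\varepsilon})$ bound was known for polynomially bounded weights, even for element updates, with amortization, and with only the optimal cost as output. Figure~\ref{fig:bounds} compares the bounds.

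\begin{figure}[t]
\centering\small
\begin{tabular}{l|l|l|l|l}
Weights & Update & Output & Update time & Source\\
\hline\hline
arbitrary & row & matching, duals & $O(n^2)$ & \cite{Kuh55,MSD07}\\
none & element & size & $O(n^{1.407})$ & \cite{BNS19}\\
none & row & size & $O(n^{1.529})$ & \cite{BNS19}\\
$1,\dots,W$ & element & weight & $O(W^{2.495}n^{1.495})$ & \cite{San07}\\
\hline
$-W,\dots,W$ & row & matching, duals & $O(n^{1.9999}\polylog W)$ & Theorem~\ref{thm:main}
\end{tabular}
\caption{Exact dynamic maximum-weight bipartite matching. The algebraic bounds are quoted as published. Later progress on matrix multiplication lowers their exponents but does not remove the polynomial dependence on $W$.}
\label{fig:bounds}
\end{figure}

\paragraph{Applications (Details in Section \ref{sub:applications}).}
The same update time holds for maximum-weight bipartite matching, minimum-weight node-disjoint $ST$-paths, negative cycle detection, and distances to a target in a digraph with negative weights.

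\paragraph{Techniques (more in Section \ref{sec:overview}).}
We maintain a subgraph with $n^{2-\Omega(1)}$ edges that contains the optimal matching, and we solve that subgraph from scratch after each update. The edges kept at a row $u$ come from a certificate that belongs to $u$ alone. Our main contribution is the design of these certificates. An update changes only a small part of each of them, however long the augmenting path is.

\paragraph{Limits.}
The saving in the exponent is small. By \cite{AW14}, a large saving in both update and pre-processing time would give a large saving for APSP. Updates of both rows and columns need $n^{2-o(1)}$ time under the Online Matrix-Vector conjecture, already without weights \cite{HKNS15,BNS19}. Our guarantee does not cover an adversary who chooses updates after seeing the matchings.

\subsection{Other Related Work}

\paragraph{Dynamic algorithms.}
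Much smaller update times are known for \emph{approximate} weighted matching, e.g.\ \cite{GP13,BDL21}. For exact distances, van den Brand, Karczmarz and Patel \cite{BKP26} recently obtained update time $O((Wn)^{1.58})$ for weights in $\{1,\dots,W\}$, which is again polynomial in $W$.

\paragraph{Thin matrix products.}
The algorithms of \cite{AV26} rest on a data structure for single entries of a thin matrix product, which also refutes the hinted conjectures of \cite{BNS19} for thin hints. We use it as a black box. Majdoddin \cite{Maj26} improves its parameters, and Saha and Ye \cite{SY26} use it for a faster static $(\min,+)$-product. We need neither improvement.

\paragraph{Sources of our tools.}
Lemmas~\ref{lem:key} and~\ref{lem:monotone} are monotonicity statements of the kind studied for assignment markets \cite{KC82,DG85}. Section~\ref{sub:build} uses the auction algorithm of Bertsekas \cite{Ber88} with the path-counting argument of Gabow and Tarjan \cite{GT89}. In Section~\ref{sub:combine}, reserving separate slack for each level is an idea from list labeling \cite{IKR81}, and spreading the work of a level over later updates is standard \cite{OL81,BNS19}. Section~\ref{sec:oracle} combines Fredman's trick \cite{Fre76}, Matou\v{s}ek's bucketing \cite{Mat91} and sampling from linear sketches \cite{FIS05}. It is close to the reduction of Chan, Vassilevska Williams and Xu \cite{CVX22} from APSP to counting triangles.

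\section{Overview of Our Algorithm}\label{sec:overview}

We think of rows as sellers and of columns as buyers. If row $i$ has price $p(i)$, then column $j$ pays $w(i,j)+p(i)$ for a unit of $i$, where $w$ is the cost matrix. We assume here that the optimal matching is unique. Let $\tau$ be a small power of $n$.

\paragraph{Reduction to Certificate Maintenance (Details in Section \ref{sub:sparse}).}
Fix a row $u$. Suppose we have prices at which every column buys $\tau$ units from its cheapest rows, and no row other than $u$ sells more than $\tau$ units. Then the optimal partner of $u$ buys all of its $\tau$ units from $u$. The reason is that the competitors of $u$ sell no more than they do in the optimal matching scaled by $\tau$, so $u$ cannot lose its customer.

We start from a certificate in which the other rows sell about $\tau-\log n$ units each. Then $u$ sells $O(n\log n)$ units and has only $O(n\log n/\tau)$ possible partners. The conclusion holds whatever the costs of the rows that sell nothing. So when a row is updated, we delete it from all certificates and keep all of its edges in the sparse graph.

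\paragraph{Local repair (Details in Section \ref{sub:repair}).}
Deleting $k$ rows leaves at most $k\tau$ units of unmet demand. We now allow each remaining row to sell one more unit. A row has to raise its price only after it has sold this unit, so at most $k\tau$ prices change. Hence a repair stays local, even if the optimal matching changes everywhere. We perform it in $O(\tau\log n)$ waves, each of which solves a small transportation problem.

Each repair uses up one unit of capacity. With batches of geometrically decreasing size, every certificate is at most $\log n$ repairs away from a freshly built one.

\paragraph{Finding the cheapest row (Details in Section \ref{sec:oracle}).}
A repair repeatedly asks for the cheapest row for a column. There are $n$ certificates, so one scan of the rows per certificate would already take quadratic time. For the initial prices the answers form a $(\min,+)$-product. Precomputing it is not enough, because the precomputed minimizer is typically a row whose price has changed. We need the minimum over the rows outside a list that is known only at query time. A minimum does not allow subtraction, but a count does. We use \cite{AV26} to count the rows that beat a given pivot, subtract the contribution of the list, and use such counts to move to better pivots. The same data structure lets us build all certificates in subcubic time (Section~\ref{sub:build}).

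\section{Preliminaries}

\paragraph{Notation.}
The set of rows is $I=\{1,\dots,n\}$, and the set of columns is $J$, with $|J|=n$. For $f:I\times J\to\Z$ and $C\subseteq J$ we write $f(i,C)=\sum_{j\in C}f(i,j)$. An \emph{assignment} is a map $Q:J\to I$, and its cost under $w$ is $\sum_j w(Q(j),j)$. It is \emph{isolated} if every other assignment that uses each row the same number of times has larger cost. A perfect matching is a bijective assignment.

We use a word RAM with $O(\log(nW))$-bit words. The notation $\Oh(\cdot)$ hides factors $n^{o(1)}\polylog W$. ``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$. We assume that $n$ exceeds a large constant, since otherwise we can recompute from scratch.

\paragraph{Known results.}
We use the following three results.

\begin{theorem}[{\cite[Theorem 3 and Corollary 26]{AV26}}]\label{thm:thin}
Let $n\ge m^{18}$, and let $X\in\Z^{n\times m}$ and $Y\in\Z^{m\times n}$ have entries of absolute value $n^{O(1)}$. After deterministic pre-processing in $O(n^2/m^{0.063})$ time, any entry of $XY$ can be computed deterministically in $O(m^{0.437})$ time.
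\end{theorem}

\begin{theorem}[\cite{BCK23}]\label{thm:flow}
In a network with $m$ arcs and integer demands, capacities and costs of absolute value at most $B$, an integral minimum-cost flow can be computed deterministically in $m^{1+o(1)}\polylog B$ time.
\end{theorem}

By standard reductions, the same bound holds with lower bounds on the arcs, and for shortest path trees in graphs without negative cycles. Distances in the residual network then give an integral optimal dual solution.

\begin{fact}[Isolation lemma \cite{MVV87}]\label{fact:isolation}
Give the elements of an $m$-element set independent uniform weights from $\{1,\dots,\rho\}$. Then any fixed nonempty family of subsets has a unique member of minimum weight with probability at least $1-m/\rho$.
\end{fact}

\section{Dynamic Weighted Matching}\label{sec:main}

In this section we prove Theorem~\ref{thm:main} from the following data structure, which we construct in Section~\ref{sec:oracle}. Let $\delta=0.00175$.

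\begin{lemma}[Exclusion oracle]\label{lem:oracle}
Let $P\in\Z^{I\times I}$ and $w\in\Z^{I\times J}$ have entries of $O(\log(nW))$ bits. After randomized pre-processing in $\Oh(n^{3-2\delta})$ time, we can answer the following query in $\Oh(n^{1-\delta}+|E|)$ time. Given $u\in I$, $j\in J$ and a list $E\subsetneq I$, return the row $i\notin E$ that minimizes $P(u,i)+w(i,j)$, taking the smallest index in case of ties. Each fixed query is answered correctly with high probability.
\end{lemma}

Until Section~\ref{sub:combine} we assume that all oracle answers are correct. We set
\[
\tau=\lceil n^{\delta/16}\rceil,\qquad h=\lfloor\log_2(n/\tau^7)\rfloor .
\]
So building an oracle takes $\Oh(n^3/\tau^{32})$ time, and a query takes $\Oh(n/\tau^{16}+|E|)$ time. Since $n$ is large, $h\ge1$ and $\tau\ge 2(h+1)$. Throughout, $w$ is a fixed matrix whose entries are multiples of $n+1$ in $[0,U]$, where $U=\poly(n)\cdot W$.

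\begin{definition}\label{def:certificate}
Let $D\subseteq I$ be a set of deleted rows, let $A=I\setminus D$, and let $u\in A$. A \emph{state} for $(u,D)$ consists of prices $p\in\Z^A$ and a flow $f\in\Z_{\ge0}^{A\times J}$ such that every column receives at most $\tau$ units and
\begin{equation}\label{eq:stable}
f(i,j)>0\quad\Longrightarrow\quad w(i,j)+p(i)\le 1+\min_{i'\in A}\bigl(w(i',j)+p(i')\bigr).
\end{equation}
The \emph{load} of row $i$ is $\load(i)=f(i,J)$. The state has \emph{capacity} $\kappa$ if $\load(i)\le\kappa$ for all $i\ne u$. Its \emph{deficit} is $\tau n-\sum_i\load(i)$. A \emph{certificate} is a state with deficit $0$ and capacity $\tau$. Its \emph{candidate set} is $F_u=\{j: f(u,j)=\tau\}$.
\end{definition}

Note that $|F_u|\le\load(u)/\tau$. Deleting a row other than $u$, together with its flow, preserves \eqref{eq:stable} and increases the deficit by the load of that row.

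Section~\ref{sub:sparse} shows that certificates locate the optimal matching. Sections~\ref{sub:repair} and~\ref{sub:build} show how to repair and how to build them, and Section~\ref{sub:combine} puts these steps together.

\subsection{Certificates imply a Sparse Graph}\label{sub:sparse}

In this subsection $w'$ is any matrix of multiples of $n+1$ that agrees with $w$ on the rows of $A=I\setminus D$.

\begin{lemma}\label{lem:key}
Let $(p,f)$ be a certificate for $(u,D)$. Let $Q$ be an assignment that is isolated under $w'$ and uses each row of $A\setminus\{u\}$ exactly once. Then every column $j$ with $Q(j)=u$ lies in $F_u$.
\end{lemma}

\begin{proof}
Put $j_u=j$. For $i\in A\setminus\{u\}$, let $j_i$ be the column with $Q(j_i)=i$. Form a digraph on $A$ with an arc $i\to i'$ whenever $i'\ne i$ and $f(i',j_i)>0$. Suppose that $f(u,j_u)<\tau$. Then the set $R$ of rows reachable from $u$ by a nonempty walk is not empty.

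Assume first that $u\notin R$. The columns $j_i$ with $i\in R$ receive all their $\tau|R|$ units from $R$, and $j_u$ receives at least one more unit from $R$. This contradicts capacity $\tau$.

So $u\in R$, and there is a simple cycle $i_1\to\dots\to i_k\to i_{k+1}=i_1$ with $2\le k\le n$. Reassign each column $j_{i_r}$ to row $i_{r+1}$. This gives a different assignment that uses each row as often as $Q$ does. The prices cancel around the cycle, so by \eqref{eq:stable} the cost increases by
\[
\sum_{r=1}^k\Bigl(w(i_{r+1},j_{i_r})+p(i_{r+1})-w(i_r,j_{i_r})-p(i_r)\Bigr)\le k\le n .
\]
The increase is a multiple of $n+1$, so it is at most $0$. This contradicts the assumption that $Q$ is isolated.
\end{proof}

The dual solution will come from assignments that are almost bijective. For rows $u\ne t$, a \emph{$(u,t)$-assignment} uses $u$ twice, $t$ not at all, and every other row once.

\begin{lemma}\label{lem:sparse}
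Suppose we have a certificate for $(u,D)$ for every $u\notin D$, and let
\[
H=(D\times J)\cup\{(u,j):u\notin D,\ j\in F_u\}.
\]
Let $t\in D$. Suppose that under $w'$ there is a unique cheapest perfect matching $M$ and, for each $u\ne t$, a unique cheapest $(u,t)$-assignment $Q_u$. Then in $\Oh(|H|)$ time we can compute $M$ and a tree that represents all $Q_u$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:key}, $H$ contains $M$. So Theorem~\ref{thm:flow} applied to $H$ finds $M$.

Let $j_i$ be the column that $M$ matches to $i$. The \emph{exchange graph} on $I$ has, for all $i\ne i'$, an arc $i\to i'$ of length $w'(i,j_{i'})-w'(i',j_{i'})$. This arc stands for handing column $j_{i'}$ to row $i$. All cycles have positive length, because $M$ is isolated.

The columns that a $(u,t)$-assignment moves give a set of arcs. Its out-degree minus in-degree is $1$ at $u$, $-1$ at $t$, and $0$ elsewhere. So it consists of a simple $u$--$t$ path and some cycles. The cost of the assignment is the cost of $M$ plus the total length of these arcs. Conversely, every simple $u$--$t$ path gives a $(u,t)$-assignment. Hence $Q_u$ corresponds to the unique shortest $u$--$t$ path.

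The first arc $u\to i'$ of this path satisfies $(u,j_{i'})\in H$. This is trivial for $u\in D$. For $u\notin D$ it follows from Lemma~\ref{lem:key}, which applies to $Q_u$ because $t\notin A$. Every arc on a shortest path to $t$ is the first arc of the shortest path from its tail. So the whole shortest path tree into $t$ uses only arcs given by $H$, and we compute it on these arcs.
\end{proof}

\subsection{Repairing a Certificate}\label{sub:repair}

We store the nonzero entries of a flow, indexed by row and by column, in balanced search trees. The loads, the prices and the candidate set are stored in the same way. We use path copying, so a modification leaves the old state intact and costs a logarithmic factor. The next lemma also needs lists of the deficient columns and of the changed prices, which we keep with the state.

\begin{lemma}\label{lem:repair}
Let $\tau/2\le\kappa\le\tau$, and let $(p,f)$ be a state for $(u,D)$ with capacity $\kappa-1$ and deficit $d\ge1$. Suppose that we have an oracle for $(P,w)$, and that $d$, $|D|$ and $|\{i\in A:p(i)\ne P(u,i)\}|$ are all $O(n/\tau^6)$.

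Then in $\Oh(dn/\tau^2)$ time we can turn $(p,f)$ into a certificate for $(u,D)$ with capacity $\kappa$. At most $d$ prices change, and $\load(u)$ grows by at most $d$.
\end{lemma}

The repair is a sequence of waves. We first describe the transportation problem that one wave solves.

Let $(p,f)$ be a state with capacity $\kappa$, and let $C\subseteq J$. For $j\in C$ let $y(j)=\min_{i\in A}(w(i,j)+p(i))$, and define
\[
c(i,j)=\begin{cases}y(j)&\text{if }f(i,j)>0,\\ w(i,j)+p(i)&\text{otherwise.}\end{cases}
\]
Under $c$, the flow $f$ serves each column of $C$ from cheapest rows only. By \eqref{eq:stable},
\begin{equation}\label{eq:c}
w(i,j)+p(i)-1\le c(i,j)\le w(i,j)+p(i).
\end{equation}
Let $S_0$ consist of $u$ and all rows with flow into $C$. For $S_0\subseteq S\subseteq A$, the problem $\mathrm{LP}(S)$ is
\[
\min\sum_{i\in S,\,j\in C}c(i,j)\,g(i,j)
\quad\text{subject to}\quad g\ge0,\quad \sum_{i\in S}g(i,j)=\tau\ \ (j\in C),\quad g(i,C)\le\kappa\ \ (i\ne u).
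\]
It is feasible because row $u$ is unconstrained. Its dual is to maximize
\[
\Phi_S(\lambda)=\tau\sum_{j\in C}\min_{i\in S}\bigl(c(i,j)+\lambda_i\bigr)-\kappa\sum_{i\in S}\lambda_i
\qquad\text{over }\lambda\ge0\text{ with }\lambda_u=0 .
\]

We need two properties. The first says that no row has to lose flow. The second says that adding rows does not raise prices.

\begin{lemma}\label{lem:noloss}
$\mathrm{LP}(S)$ has an integral optimal solution $g$ with $g(i,C)\ge f(i,C)$ for all $i\in S$.
\end{lemma}

\begin{proof}
Take an integral optimal $g$ with the smallest $\ell_1$-distance to $f$ on $S\times C$. View $g-f$ as a flow, with an arc $i\to j$ where $g(i,j)>f(i,j)$ and an arc $j\to i$ where $g(i,j)<f(i,j)$. No column has positive net outflow.

Suppose that $g(i,C)<f(i,C)$. Then $i$ has negative net outflow. So a simple path leads to $i$ from a node with positive net outflow, and this node is a row. Move $g$ one unit towards $f$ on every arc of the path. The result is feasible, since only the sum of row $i$ grows, and it stays at most $f(i,C)$. Each column on the path replaces one unit by a unit from a row that serves it in $f$. Such a row is a cheapest one, so the cost does not increase. This contradicts the choice of $g$.
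\end{proof}

\begin{lemma}\label{lem:monotone}
Let $S\subseteq S'$, let $\lambda$ maximize $\Phi_S$, and let $\lambda'$ maximize $\Phi_{S'}$. Let $\mu$ equal $\min(\lambda,\lambda')$ on $S$ and $\lambda'$ on $S'\setminus S$. Then $\mu$ maximizes $\Phi_{S'}$.
\end{lemma}

\begin{proof}
Let $\nu=\max(\lambda,\lambda')$ on $S$. Since $\Phi_S(\nu)\le\Phi_S(\lambda)$, it suffices to show
\[
\Phi_{S'}(\mu)+\Phi_S(\nu)\ge\Phi_{S'}(\lambda')+\Phi_S(\lambda).
\]
The linear terms on the two sides agree. Fix a column $j$. Let $\alpha$ and $\alpha'$ be the minima over $i\in S$ of $c(i,j)+\lambda_i$ and of $c(i,j)+\lambda'_i$. Let $\beta$ be the minimum of $c(i,j)+\lambda'_i$ over $S'\setminus S$. Up to the factor $\tau$, column $j$ contributes at least $\min(\alpha,\alpha',\beta)+\max(\alpha,\alpha')$ to the left side and exactly $\min(\alpha',\beta)+\alpha$ to the right side. These are equal if $\alpha\ge\alpha'$. If $\alpha<\alpha'$, the inequality follows from $\min(\alpha',\beta)-\min(\alpha,\beta)\le\alpha'-\alpha$.
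\end{proof}

We cannot afford to read all of $A\times C$. The next lemma solves $\mathrm{LP}(A)$ while reading only a few rows.

\begin{lemma}\label{lem:wave}
Let $\kappa\ge\tau/2$ and $1\le|C|=O(n/\tau^5)$. Suppose that we have an oracle for $(P,w)$, and that $|D|$ and $|\{i\in A:p(i)\ne P(u,i)\}|$ are $O(n/\tau^6)$. Then in $\Oh(|C|\,n/\tau^4)$ time we can find the nonzero entries of $g\in\Z_{\ge0}^{A\times C}$ and $\lambda\in\Z_{\ge0}^A$ with $\lambda_u=0$ such that
\begin{enumerate}
\item[(a)] each column of $C$ receives $\tau$ units, $g(i,C)\ge f(i,C)$ for all $i$, and $g(i,C)\le\kappa$ for all $i\ne u$;
\item[(b)] if $g(i,j)>0$, then $i$ minimizes $c(i,j)+\lambda_i$ over $A$;
\item[(c)] if $\lambda_i>0$, then $g(i,C)=\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be any set of $O(n/\tau^4)$ rows. We can find a row of $A\setminus S$ that minimizes $w(i,j)+p(i)$ in $\Oh(n/\tau^4)$ time. To do so, we query the oracle with the list consisting of $D$, $S$ and the rows with changed prices, and we inspect the rows of $A\setminus S$ with changed prices directly. With $S=\emptyset$ this gives the values $y(j)$.

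\paragraph{Choosing the rows.}
Start with $S=S_0$ and call all columns of $C$ \emph{open}. Round $r=0,1,\dots$ has three steps.
\begin{enumerate}
\item For each open column $j$ in turn, repeat the following $2^r$ times: find a row of $A\setminus S$ that minimizes $c(i,j)=w(i,j)+p(i)$, and add it to $S$. We say that $j$ \emph{draws} this row.
\item Compute an integral maximizer $\lambda$ of $\Phi_S$. By Lemma~\ref{lem:monotone} we can make it at most the maximizer of the previous round on the rows of that round.
\item Close every column that has drawn a row $i$ with $\lambda_i=0$.
\end{enumerate}
We stop when no column is open. If $S$ becomes $A$, we stop after the second step of that round.

By complementary slackness, a row with $\lambda_i>0$ sends $\kappa\ge\tau/2$ units in an optimal solution. So there are at most $2|C|$ such rows. A column that is open after round $r$ has drawn at least $2^r$ of them, and no row is drawn twice. Hence at most $2|C|/2^r$ columns remain open. It follows that there are $O(\log n)$ rounds, each with at most $4|C|$ draws. Since $|S_0|\le1+\tau|C|$, we always have $|S|=O(\tau|C|)=O(n/\tau^4)$.

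\paragraph{The solution.}
For the final $S$, solve $\mathrm{LP}(S)$ with the additional constraints $g(i,C)\ge f(i,C)$. By Lemma~\ref{lem:noloss}, the result $g$ is optimal for $\mathrm{LP}(S)$ itself. Extend $g$ and $\lambda$ by zero outside $S$. Then (a) holds. Complementary slackness gives (c), and it gives (b) with $S$ in place of $A$.

If $S\ne A$, then every column $j$ is closed. It has drawn a row $i$ whose value $\lambda_i$ was $0$ at some point and is therefore still $0$. Every row $i'\in A\setminus S$ was available at that draw, so $c(i',j)\ge c(i,j)+\lambda_i$. This proves (b).

We made $O(|C|\log n)$ searches for a cheapest row and solved $O(\log n)$ flow problems with $O(|S||C|)$ arcs. The time is $\Oh(|C|\,n/\tau^4)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Call a row $i\ne u$ \emph{full} if $\load(i)=\kappa$. At the start no row is full. While the deficit is positive, we perform the following wave.
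\begin{enumerate}
\item Let $C$ consist of the columns that receive fewer than $\tau$ units and the columns that receive flow from a full row.
\item Compute $g$ and $\lambda$ by Lemma~\ref{lem:wave}. Replace $f$ by $g$ on $A\times C$, and replace $p$ by $p+\lambda$.
\item For each row $i\ne u$ whose load now exceeds $\kappa$, remove the excess from its flow to the columns outside $C$.
\end{enumerate}
The last step is possible because $g(i,C)\le\kappa$.

\paragraph{The result is a state.}
For $j\in C$, condition \eqref{eq:stable} follows from (b) and \eqref{eq:c}. By (c), a row with $\lambda_i>0$ loses all of its flow outside $C$. So for $j\notin C$, the left side of \eqref{eq:stable} is unchanged wherever flow remains, and the right side has not decreased. The capacity is $\kappa$. The price of $u$ never changes, and by \eqref{eq:stable} a raised price is at most $p(u)+U+1$. So all prices keep $O(\log(nW))$ bits.

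\paragraph{The repair is local.}
Let $x_i=g(i,C)-f(i,C)\ge0$, where $f$ is the flow before the wave. The load of $i\ne u$ becomes $\min(\kappa,\load(i)+x_i)$, and the load of $u$ grows by $x_u$. So no wave decreases a load, and over all waves the loads grow by at most $d$ in total. In particular $\load(u)$ grows by at most $d$, and at most $d$ rows ever become full. A row whose price rises is full from then on, so at most $d$ prices change. Moreover $|C|\le d+\tau d=O(n/\tau^5)$. Hence the hypotheses of Lemma~\ref{lem:wave} hold in every wave.

\paragraph{The number of waves.}
The sum of all $x_i$ is the deficit before the wave. The deficit after the wave is the total excess removed. A full row has $f(i,C)=\kappa$ by the choice of $C$, so it has $x_i=0$. Any other row $i\ne u$ with $x_i\ge1$ has excess at most $x_i-1\le(1-1/\tau)x_i$, because $x_i\le\tau$. So each wave multiplies the deficit by at most $1-1/\tau$, and there are $O(\tau\log n)$ waves. Each takes $\Oh(\tau d\cdot n/\tau^4)$ time, which gives $\Oh(dn/\tau^2)$ in total.
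\end{proof}

\subsection{Building the Certificates}\label{sub:build}

\begin{lemma}\label{lem:build}
In $\Oh(n^3/\tau^8)$ time we can compute a matrix $P$, an oracle for $(P,w)$, and for every $u\in I$ a certificate for $(u,\emptyset)$ with capacity $\tau-h$ and $\load(u)=O(n\log n)$. The prices of this certificate differ from $P(u,\cdot)$ in at most $n/\tau^6$ rows.
\end{lemma}

The idea is to run an auction for each $u$, to abandon the few bidders that would take long, and to serve these by one repair.

\begin{proof}
Let $\kappa_0=\tau-h-1$ and $N=\tau n$, and fix $u$. Create $N$ \emph{bidders}, namely $\tau$ copies of each column. Create $N$ \emph{objects}, namely $\kappa_0$ copies of each row $i\ne u$ and $N-\kappa_0(n-1)=O(n\log n)$ copies of $u$. Copies inherit their costs from $w$. Each object $o$ has a price $\pi(o)$, initially $0$. For a bidder $b$, let $y(b)$ be the minimum of $w(o,b)+\pi(o)$ over the remaining objects. A matching is \emph{$\varepsilon$-stable} if $w(o,b)+\pi(o)\le y(b)+\varepsilon$ for all of its pairs $(o,b)$.

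\paragraph{The auction.}
Let $\varepsilon$ run through the powers of two from $2^{\lceil\log_2U\rceil}$ down to $1$. Let $\sigma$ be the number of these scales, and let $L=3\sigma\tau^7$. Each scale starts with a $2\varepsilon$-stable perfect matching $M'$ between the remaining bidders and objects. For the first scale any perfect matching will do. Let $\pi_0$ and $y_0$ be the values of $\pi$ and $y$ at the start of the scale.

We begin with an empty matching $M$. While some bidder $b$ is neither matched nor frozen, we compute $y(b)$. If $y(b)>y_0(b)+L\varepsilon$, we freeze $b$. Otherwise $b$ takes an object that attains $y(b)$, the previous owner of this object becomes unmatched, and its price rises by $\varepsilon$. At the end of the scale we remove the frozen bidders and the unmatched objects. The values $y(b)$ never decrease, so $M$ is then an $\varepsilon$-stable perfect matching of what remains.

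When $b$ takes $o$, we have
\[
w(o,b)+\pi(o)\le y_0(b)+L\varepsilon\le w(o,b)+\pi_0(o)+L\varepsilon .
\]
So each object is taken at most $L+1$ times per scale. The auction therefore computes $O(\sigma NL)=\Oh(n\tau^8)$ values $y(b)$, and all prices stay below $4(L+1)U$.

\paragraph{Few bidders freeze.}
Consider the end of a scale, before the removal. Let $\Delta(o)=\pi(o)-\pi_0(o)$ and $\Delta(b)=y(b)-y_0(b)$. Stability of $M'$ at the start and of $M$ at the end gives
\[
\Delta(b)\le\Delta(o)+2\varepsilon\quad\text{for }(o,b)\in M',\qquad
\Delta(o)\le\Delta(b)+\varepsilon\quad\text{for }(o,b)\in M .
\]
From a frozen bidder $b$, follow $M'$ and $M$ alternately until we reach an object that is unmatched in $M$. This object was never taken in this scale, so its price is unchanged. If the path has $k$ objects, then $L\varepsilon<\Delta(b)\le3k\varepsilon$. These paths are disjoint, so at most $3N/L$ bidders freeze. Over all scales we remove at most $3\sigma N/L=n/\tau^6$ bidders.

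\paragraph{Running all auctions together.}
Let $p(i)$ be the least price of a remaining copy of row $i$, and let $p(i)=6(L+1)U$ if no copy remains. For a copy $b$ of column $j$ we have $y(b)=\min_i(w(i,j)+p(i))$. We keep the copies of each row in a heap.

We run the $n$ auctions in epochs. At the start of an epoch we build an oracle for $(P,w)$, where row $u$ of $P$ is the current vector $p$ of auction $u$. Each auction then runs until it has computed $K=\lceil n/\tau^{16}\rceil$ values $y(b)$ or has finished a scale. Before that point at most $K$ of its row prices have changed. So each value $y(b)$, and an object that attains it, can be found with one oracle query and a scan of the changed rows, in $\Oh(n/\tau^{16})$ time. There are $\Oh(n\tau^8/K)=\Oh(\tau^{24})$ epochs, and the total time is
\[
\Oh\Bigl(n\cdot n\tau^8\cdot\frac{n}{\tau^{16}}+\tau^{24}\cdot\frac{n^3}{\tau^{32}}\Bigr)=\Oh(n^3/\tau^8).
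\]

\paragraph{Finishing.}
Let $f(i,j)$ be the number of copies of $j$ that are matched to copies of $i$ at the end. The last scale has $\varepsilon=1$, so $(p,f)$ is a state for $(u,\emptyset)$. It has capacity $\kappa_0$, deficit at most $n/\tau^6$, and $\load(u)=O(n\log n)$. We build an oracle for the matrix $P$ of final prices, and apply Lemma~\ref{lem:repair} with $\kappa=\tau-h$ to each state with positive deficit. This takes $\Oh(n\cdot(n/\tau^6)\cdot n/\tau^2)=\Oh(n^3/\tau^8)$ time.
\end{proof}

\subsection{Combining the Parts}\label{sub:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a^{(T)}$ be the input matrix after $T$ updates. Whenever an entry is set, we draw a fresh uniform $r(i,j)\in\{1,\dots,\rho\}$, where $\rho$ is a large polynomial in $n$. We work with the matrix
\[
w^{(T)}(i,j)=(n+1)\Bigl(n\rho\,\bigl(a^{(T)}(i,j)+W\bigr)+r(i,j)\Bigr).
\]
The sums of $r$ over two assignments differ by less than $n\rho$. So within any family of assignments, a cheapest one under $w^{(T)}$ is also cheapest under $a^{(T)}$.

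\paragraph{Versions.}
A \emph{version} of level $\ell$ for time $T$ has a root time $T_0\le T$ and refers to the fixed matrix $w=w^{(T_0)}$. Its set $D$ consists of the rows changed by updates $T_0+1,\dots,T$. For every $u\notin D$ it holds a certificate for $(u,D)$ with capacity $\tau-\ell$. We compute a version $V(\ell,T)$ for each $0\le\ell\le h$ and each multiple $T$ of $2^\ell$.
\begin{itemize}
\item $V(h,T)$ is built from $w^{(T)}$ by Lemma~\ref{lem:build} and has root time $T$. The pre-processing builds $V(h,0)$, which also serves as $V(\ell,0)$ for all $\ell$.
\item For $\ell<h$ and $T>0$, let $T'$ be the largest multiple of $2^{\ell+1}$ with $T'\le T-2^{\ell+1}$, or $0$ if that multiple is negative. Then $T-T'\le3\cdot2^\ell$. We obtain $V(\ell,T)$ from its \emph{parent} $V(\ell+1,T')$ and keep the root time and the oracle. We discard the certificates of the rows changed by updates $T'+1,\dots,T$, and delete these rows from all other certificates. Then we apply Lemma~\ref{lem:repair} with $\kappa=\tau-\ell$ to each state with positive deficit.
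\end{itemize}

Along the chain from a root to any version, at most $3\cdot2^h\le3n/\tau^7$ rows are deleted. So for each $u$, the deficits repaired along the chain sum to $O(n/\tau^6)$. This also bounds the number of prices that differ from those in the oracle, so Lemma~\ref{lem:repair} always applies. It also shows that $\load(u)$ stays $O(n\log n)$, and hence $|F_u|=O(n\log n/\tau)$.

\paragraph{Worst-case update time.}
We spread the computation of $V(\ell,T)$ evenly over updates $T,\dots,T+2^\ell-1$. Its parent is ready in time, since it was built in the pre-processing or finished by update $T'+2^{\ell+1}-1<T$. Rows are stored as arrays that are never overwritten, and certificates use path copying. So starting a new version requires copying only $O(n)$ pointers. One version per level is under construction at any time. The work per update is
\[
\Oh\Bigl(\frac{n\cdot 2^\ell\tau\cdot n/\tau^2}{2^\ell}\Bigr)\ \text{ at each level }\ell<h,
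\qquad
\Oh\Bigl(\frac{n^3/\tau^8}{2^h}\Bigr)\ \text{ at level }h .
\]
Both bounds are $\Oh(n^2/\tau)$.

\paragraph{The output.}
Let $t$ be the row changed by update $T$. The version $V(0,T)$ is completed during this update, and its set $D$ contains $t$. We apply Lemma~\ref{lem:sparse} with $w'=w^{(T)}$. Since $|H|=O(n^2\log n/\tau)$, this takes $\Oh(n^2/\tau)$ time.

Let $\OPT$ be the cost of $M$ under $a^{(T)}$. Let $\OPT_u$ be the cost of $Q_u$ under $a^{(T)}$, and put $\OPT_t=\OPT$. We obtain all these values by summing along the tree. We output $M$, $\OPT$ and the prices
\begin{equation}\label{eq:prices}
p^*(u)=\OPT-\OPT_u .
\end{equation}
As in the proof of Lemma~\ref{lem:sparse}, $-p^*(u)$ is the distance from $u$ to $t$ in the exchange graph of $M$ under $a^{(T)}$, which has no negative cycle. The triangle inequality for the arc $u\to i$ says that $a^{(T)}(i,j_i)+p^*(i)\le a^{(T)}(u,j_i)+p^*(u)$. So $p^*$ is a dual solution.

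We have $\delta/16>0.000109$ and $\delta/2=0.000875$. Hence the update time $\Oh(n^2/\tau)$ and the pre-processing time $\Oh(n^3/\tau^8)$ are within the claimed bounds.

\paragraph{Probability of success.}
Fix a sequence of polynomially many updates. At each time, apply Fact~\ref{fact:isolation} to the perfect matchings that are optimal under $a^{(T)}$, and to the optimal $(u,t)$-assignments for each $u\ne t$. A union bound shows that the uniqueness assumptions of Lemma~\ref{lem:sparse} hold at all times with high probability.

The correct answer to an oracle query does not depend on the random choices of the oracle. So for fixed values $r(i,j)$, the run in which all answers are correct makes a fixed sequence of polynomially many queries. With high probability the oracles answer all of these correctly, and then the actual run is that run. We abandon any computation that exceeds its time bound, so the bounds hold in every run.

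Finally, the correct values of $\OPT$ and $p^*$ depend only on $a^{(T)}$ and $t$. Consider an adversary that sees only these outputs, and fix its random choices. Answering it correctly produces one fixed update sequence. With high probability the algorithm is correct on this sequence, and then the actual interaction produces exactly this sequence.
\end{proof}

\subsection{Applications}\label{sub:applications}

\begin{corollary}
For graphs on a fixed set of $n$ nodes with integer weights in $[-W,W]$, the following problems can be solved with the bounds of Theorem~\ref{thm:main}. On any fixed sequence of polynomially many operations, all answers are correct with high probability.
\begin{enumerate}
\item Maintain a maximum-weight matching, or a minimum-weight perfect matching, of a bipartite graph. An update replaces the edges of one left node.
\item Let $S,T$ be fixed disjoint node sets of equal size in a digraph with nonnegative weights. Maintain $|S|$ node-disjoint paths from $S$ to $T$ of minimum total weight, if such paths exist. An update replaces the outgoing edges of one node.
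\item Under the same updates, report whether a loopless digraph has a negative cycle. If it has none, a query $t$ returns the distances from all nodes to $t$.
\end{enumerate}
\end{corollary}

\begin{proof}
For maximum-weight matching, pad the two sides to equal size. Give an edge of weight $x$ the cost $-\max(x,0)$, give a missing edge the cost $0$, and drop the pairs of cost $0$ from the output. In all other cases give a missing edge the cost $2nW+1$. Such an entry is used only when it cannot be avoided.

For the second problem, let $V$ be the node set. Take rows $V\setminus T$ and columns $V\setminus S$, and give each entry $(v,v)$ the cost $0$. A perfect matching without missing edges consists of $|S|$ disjoint paths from $S$ to $T$, together with cycles and loops on the other nodes. Conversely, any such paths extend to a perfect matching by loops. Cycles have nonnegative weight, so the optima agree.

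For the third problem, take rows and columns $V$ with a zero diagonal. There is a negative cycle if and only if $\OPT<0$. Otherwise the identity is an optimal matching, and its exchange graph is the input graph with the expensive edges added. We answer a query by rewriting row $t$ with its current contents. By \eqref{eq:prices}, $-p^*(u)$ is the distance from $u$ to $t$, where a value above $nW$ means that $t$ is unreachable.
\end{proof}

\section{The Exclusion Oracle}\label{sec:oracle}

It remains to prove Lemma~\ref{lem:oracle}. Replace $P(u,i)$ by $nP(u,i)+i$ and $w$ by $nw$. For fixed $u$ and $j$, the \emph{keys} $P(u,i)+w(i,j)$ are now distinct, and their order breaks ties as required. Let
\[
x=n^{1/18},\qquad s=\lfloor x^{0.4685}\rfloor,\qquad b=\lfloor x^{0.5315}\rfloor .
\]
Split $I$ into $\lceil n/s\rceil$ \emph{groups} of at most $s$ rows. For a row $z$, let $B(u,j,z)$ be the set of rows in the group of $z$ whose key is smaller than the key of $z$. We first show how to sum over these sets.

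\begin{lemma}\label{lem:sum}
Let $\varphi:I\to\{0,\dots,n\}$. After deterministic pre-processing in $\Oh(n^3/x^{0.063})$ time, we can compute $\sum_{i\in B(u,j,z)}\varphi(i)$ for any $u,j,z$ in $\Oh(x^{0.437})$ time.
\end{lemma}

\begin{proof}
For distinct rows $i,z$ of one group, we have $i\in B(u,j,z)$ if and only if
\[
\underbrace{P(u,i)-P(u,z)}_{\alpha_{iz}(u)}<\underbrace{w(z,j)-w(i,j)}_{\beta_{iz}(j)} .
\]
The two sides are never equal. Sort the $2n$ numbers $\alpha_{iz}(u)$ and $\beta_{iz}(j)$, and cut the sorted list into $b$ buckets of size $O(n/b)$.

For each $z$, define matrices $X_z$ and $Y_z$ whose inner index is a pair $(i,k)$, where $i\ne z$ is in the group of $z$ and $1\le k\le b$. Let $X_z(u,(i,k))=\varphi(i)$ if $\alpha_{iz}(u)$ lies in bucket $k$. Let $Y_z((i,k),j)=1$ if $\beta_{iz}(j)$ lies in a bucket after $k$. All other entries are $0$. Then $(X_zY_z)(u,j)$ is the desired sum, restricted to those $i$ for which $\alpha_{iz}(u)$ and $\beta_{iz}(j)$ lie in different buckets. We pad the inner dimension to $sb$, which is $\Theta(x)$ and at most $x$. By Theorem~\ref{thm:thin}, the $n$ products are pre-processed in $O(n^3/x^{0.063})$ time, and an entry takes $O(x^{0.437})$ time.

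For each of the at most $ns$ pairs $(i,z)$, only $O(n^2/b)$ pairs $(u,j)$ share a bucket. We enumerate them and accumulate their contributions in a dictionary indexed by $(u,j,z)$. This takes $\Oh(n^3s/b)=\Oh(n^3/x^{0.063})$ time. Sorting and writing down the matrices take $\Oh(n^2x)$ time. A query adds the dictionary value, if there is one, to the entry of the product.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Draw independent sets $R_1,\dots,R_m\subseteq I$, where $m=\Theta(\log^2n)$, as follows. For each set choose $\ell$ uniformly from $\{1,\dots,\lceil\log_2n\rceil+1\}$, and include each row independently with probability $2^{-\ell}$. For each $k$, apply Lemma~\ref{lem:sum} to the indicator function of $R_k$, and to the function that equals $i$ for $i\in R_k$ and $0$ elsewhere. The pre-processing time is $\Oh(n^3/x^{0.063})=\Oh(n^{3-2\delta})$.

\paragraph{Queries.}
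Given $(u,j,E)$, we find the minimum in each group separately and return the best of these. In a group that is not contained in $E$, start with the first row $z\notin E$ as the pivot. For $k=1,\dots,m$, compute the size and the sum of the elements of
\[
\bigl(B(u,j,z)\setminus E\bigr)\cap R_k .
\]
This takes two calls to Lemma~\ref{lem:sum}, after which we subtract the contributions of the members of $E$ in the group by inspecting them. If the size is $1$, then the sum identifies the element, and this element becomes the new pivot $z$. The total time is
\[
\Oh\bigl((n/s)\,x^{0.437}+|E|\bigr)=\Oh\bigl(n/x^{0.0315}+|E|\bigr)=\Oh\bigl(n^{1-\delta}+|E|\bigr).
\]

\paragraph{Correctness.}
Suppose that $q=|B(u,j,z)\setminus E|\ge1$ before step $k$. The current pivot is independent of $R_k$. With probability $\Omega(1/\log n)$, the parameter $\ell$ of $R_k$ satisfies $2q\le2^\ell<4q$. In that case exactly one of the $q$ rows lies in $R_k$ with probability $q2^{-\ell}(1-2^{-\ell})^{q-1}\ge1/8$. This row is uniform among the $q$ rows, so with probability at least $1/2$ the new value of $q$ is at most half of the old one.

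Thus $q$ never increases, and whatever happened before, each step halves it with probability $\Omega(1/\log n)$. By a Chernoff bound, with high probability $q=0$ after $m$ steps. The pivot then has the smallest key outside $E$ in its group. A union bound over the groups completes the proof.
\end{proof}

\section{Open Problems}

\paragraph{The exponent.}
We did not optimize the exponent. Section~\ref{sec:main} turns an exclusion oracle with saving $\delta$ into update time $n^{2-\delta/16+o(1)}$. Can the loss of the factor $16$ be avoided? Can the oracle be replaced by an arbitrary truly subcubic APSP algorithm? Together with \cite{AW14}, this would make dynamic assignment and static APSP equivalent.

\paragraph{Derandomization.}
Randomness enters only in the oracle and in tie-breaking. Tie-breaking seems to be the harder issue, because the certificates of different rows must refer to the same optimal matching. Is there an algorithm that is correct against an adversary who sees the matchings?

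\paragraph{General graphs and flows.}
Lemma~\ref{lem:key} uses bipartiteness. We do not know a subquadratic update time for exact weighted matching in general graphs, or for minimum-cost flow with unit edge capacities.

\end{document}
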